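\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Xc}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\OM}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp regularity of the topography]{The sharp regularity of the topography for the stability of the lake equations}
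\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much H\"older regularity a lake needs for the lake equations with bounded vorticity to be well posed and stable under perturbations of the topography. Both properties hold if the shore is $C^{1,1/2}$ and the depth is $C^{1/2}$, up to a power of the distance to the shore. The stability theorem of Lacave, Nguyen and Pausader required $C^3$ in both places. Each of the two exponents is optimal: below it, uniqueness and stability fail. In particular, Yudovich's uniqueness theorem for the unforced Euler equations is false in a bounded simply connected domain which is $C^{1,\beta}$ for every $\beta<1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The lake equations govern the depth-averaged horizontal velocity $v$ of an ideal fluid in a basin with surface $\OM\subset\R^2$ and depth $b=b(x)$. With $\pi$ the pressure and $\nu$ the unit normal, they read
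\begin{equation}\label{lake}
\left\{\begin{aligned}
&\pd_t(bv)+\dv(bv\otimes v)+b\na\pi=0,\quad \dv(bv)=0&&\text{in }\R_+\times\OM,\\
&bv\cdot\nu=0&&\text{on }\R_+\times\pd\OM .
\end{aligned}\right.
\end{equation}

For $b\equiv1$ these are the Euler equations, whose solutions with bounded vorticity are unique in smooth domains by the theorem of Yudovich \cite{Yu}. That theorem was carried over to smooth positive depths by Levermore, Oliver and Titi \cite{LOT}, and to depths vanishing at the shore by Bresch and M\'etivier \cite{BM}. Building on \cite{GVL}, Lacave, Nguyen and Pausader \cite[Theorem 1.5]{LNP} proved that the solutions are stable when the lake $(\OM,b)$ is perturbed in a very weak topology, provided the limiting lake is of class $C^3$. For rougher limits they obtained convergence of a subsequence, and they left uniqueness open. The compactness part has since been extended to islands which shrink to a point by Hientzsch, Lacave and Miot \cite{HLM}, who again point out that uniqueness is open for non-smooth lakes.

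More is known for a flat bottom. Uniqueness holds in domains with acute corners \cite{LMW}, and in a large class of domains if the vorticity is constant near the boundary \cite{HZ}. For general bounded vorticity, Agrawal and Nahmod \cite{AN} proved it in $C^{1,\beta}$ domains whose boundary belongs to $H^{3/2}$. This covers all $\beta>1/2$ and leaves general $C^{1,\beta}$ domains with $\beta\le1/2$ open.

\emph{The purpose of this paper is to find the exact H\"older regularity of the shore and of the bottom at which uniqueness and stability hold.} The answer is $C^{1,1/2}$ for the shore and $C^{1/2}$ for the bottom, endpoints included.

\medskip

For $0<\beta<1$, we call $(\OM,b)$ a \emph{lake of class $\beta$} if the following hold.
\begin{itemize}
\item[(H1)] $\OM=\widetilde\OM\setminus\bigcup_{k=1}^N\Cc^k$ with $N\ge0$, where $\widetilde\OM$ is a bounded Jordan domain, the islands $\Cc^k\subset\widetilde\OM$ are disjoint closed Jordan domains, and the $N+1$ boundary curves are $C^{1,\beta}$.
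\item[(H2)] The depth $b$ is positive and locally $C^\beta$ in $\OM$.
\item[(H3)] Near the $k$-th boundary curve, $0\le k\le N$, we have $b=c\,d^{a_k}$. Here $a_k\ge0$, the function $c$ is positive and $C^\beta$ up to the boundary, and $d\in C^{1,\beta}$ is positive in $\OM$ with $d=0$, $\na d\neq0$ on $\pd\OM$.
\end{itemize}
Both vertical walls ($a_k=0$) and beaches ($a_k>0$) are allowed. The smooth lakes of \cite{LNP} are of class $\beta$ for every $\beta$.

\subsection{Weak formulation}
We use the vorticity formulation of \cite{LNP}, with conserved circulations. Fix functions $\chi^k\in C_c^\infty(\widetilde\OM)$ with disjoint supports such that $\chi^k=1$ near $\Cc^k$. The circulation of $v$ around $\Cc^k$ is
\[
\gamma^k(v)=-\int_\OM(\na^\perp\chi^k\cdot v+\chi^k\curl v)\,dx,\qquad \na^\perp=(-\pd_2,\pd_1).
\]

\begin{definition}\label{def-weak}
A global weak solution with data $\om^0\in L^\infty(\OM)$ and $\gamma\in\R^N$ is a pair $(v,\om)$ with $\om\in L^\infty(\R_+\times\OM)$ and $\sqrt b\,v\in L^\infty(\R_+;L^2(\OM))$ such that, at almost every time,
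\begin{equation}\label{divcurl}
\int_\OM bv\cdot\na\zeta\,dx=0\quad\forall\zeta\in H^1(\OM),\qquad \curl v=b\om,\qquad \gamma^k(v)=\gamma^k\quad(1\le k\le N),
\end{equation}
and, for all $\zeta\in C_c^\infty([0,\infty)\times\OM)$,
\begin{equation}\label{transport}
\int_0^\infty\!\!\int_\OM b\om\,(\pd_t\zeta+v\cdot\na\zeta)\,dx\,dt+\int_\OM b\om^0\zeta(0,\cdot)\,dx=0 .
\end{equation}
\end{definition}

We always take the representative of $\om$ which is weakly-$*$ continuous in time. Then \eqref{divcurl} determines $v(t)$ for every $t$ (Lemma \ref{lem-BS}). Global weak solutions exist on every lake of class $\beta>0$, by \cite[Theorem 1.6]{LNP}. In Section \ref{sec-WP} we prove the following.

\begin{theorem}\label{thm-WP}
Let $(\OM,b)$ be a lake of class $1/2$. For all $\om^0\in L^\infty(\OM)$ and $\gamma\in\R^N$ there is exactly one global weak solution. Its vorticity is transported by a flow which preserves the measure $b\,dx$.
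\end{theorem}

\subsection{Assumptions}
We consider lakes $(\OM_n,b_n)$ of class $1/2$ with the same number of islands as $\OM$, all contained in a ball $D$. No uniformity is asked of the norms and exponents in (H1)--(H3). Depths, velocities and vorticities are extended by zero to $D$. The notion of convergence is that of \cite[Definition 1.4]{LNP}.

\begin{definition}\label{def-conv}
The lakes $(\OM_n,b_n)$ converge to $(\OM,b)$ if
\begin{itemize}
\item $\overline D\setminus\widetilde\OM_n\to\overline D\setminus\widetilde\OM$ and $\Cc^k_n\to\Cc^k$ for the Hausdorff distance;
\item $b_n$ is bounded in $L^\infty(D)$ and $b_n\to b$ in $L^1_{\rm loc}(\OM)$;
\item $\liminf_n\inf_Kb_n>0$ for every compact set $K\subset\OM$.
\end{itemize}
\end{definition}

On the data we assume that
\begin{equation}\label{data}
\sup_n\|\om_n^0\|_{L^\infty}<\infty,\qquad b_n\om_n^0\rightharpoonup b\om^0\ \text{ in }L^1(D),\qquad\gamma_n\to\gamma .
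\end{equation}
The second condition is the form in which the weak convergence of the vorticity enters the proof in \cite{LNP}. If $|\OM_n\setminus\OM|\to0$, it is equivalent to $\om_n^0\rightharpoonup\om^0$.

\subsection{Main results}
The first result is the stability theorem.

\begin{theorem}\label{thm-stab}
Let $(\OM,b)$ be a lake of class $1/2$, let $(\OM_n,b_n)$ converge to $(\OM,b)$, and assume \eqref{data}. Let $(v_n,\om_n)$ and $(v,\om)$ be the corresponding global weak solutions. Then, along the whole sequence and for every $T>0$,
\begin{equation}\label{conv}
\sqrt{b_n}\,v_n\to\sqrt b\,v\ \text{ in }C([0,T];L^2(D)),\qquad\om_n\rightharpoonup\om\ \text{ weakly-$*$ in }L^\infty(\R_+\times\OM).
\end{equation}
If moreover $\sqrt{b_n}\,\om_n^0\to\sqrt b\,\om^0$ in $L^2(D)$, then $\sqrt{b_n}\,\om_n\to\sqrt b\,\om$ in $C([0,T];L^2(D))$.
\end{theorem}

For a $C^3$ limiting lake, the convergence of $\sqrt{b_n}v_n$ in $L^2((0,T)\times D)$ is what is proved in \cite[Section 3]{LNP}. The second result shows that $1/2$ cannot be lowered for the shore, even if the bottom is flat, nor for the bottom, even if the shore is a circle.

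\begin{theorem}\label{thm-sharp}
There is a lake $(\OM,b)$ without islands of each of the following two kinds:
\begin{itemize}
\item[(I)] $b\equiv1$, and $\pd\OM$ is $C^{1,\beta}$ for every $\beta<1/2$;
\item[(II)] $\OM$ is the unit disc, $1/2\le b\le2$, and $b\in C^\beta(\overline\OM)$ for every $\beta<1/2$;
\end{itemize}
on which some $\om^0\in C(\overline\OM)\cap C^\infty(\OM)$ gives rise to two different global weak solutions. In both cases the lake is $C^\infty$ away from one point of the shore. Moreover, there are $C^\infty$ lakes converging to $(\OM,b)$, and smooth data satisfying \eqref{data}, such that $\sqrt{b_n}v_n$ has no limit in $L^2((0,1)\times D)$.
\end{theorem}

Case (I) concerns the Euler equations without force. Together with Theorem \ref{thm-WP}, it shows that Yudovich's theorem holds in all $C^{1,\beta}$ domains if and only if $\beta\ge1/2$. We know of no earlier example of non-uniqueness for these equations with bounded vorticity in a bounded domain. The recent unforced examples in the plane \cite{Choi,Coi,HQSZ} have unbounded vorticity, as they must. Our theorems do not decide the case of obtuse corners, nor that of a vorticity which is smooth up to a rough shore.

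The exponent $1/2$ has a simple origin. On a lake of class $\beta$ the velocity is only $C^\beta$, and the Calder\'on--Zygmund estimate used in \cite{BM,LNP} fails. However, the part of the velocity which is linear in the roughness only makes the trajectories wiggle, and a fixed change of variables removes it. What remains is quadratic in the roughness, hence of regularity $2\beta$. It is log-Lipschitz for $\beta=1/2$, whereas for $\beta<1/2$ it can produce an arbitrarily strong shear.

\section{Well-posedness of the lake equations for lakes of class $1/2$}\label{sec-WP}

The proof of Theorem \ref{thm-WP} has three parts:
\begin{itemize}
\item up to a log-Lipschitz error, the increments of any velocity with bounded vorticity are dictated by one vector field which depends only on the lake (Proposition \ref{prop-struct});
\item this yields coordinates in which all such velocities are log-Lipschitz (Proposition \ref{prop-Theta});
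\item two flows are compared in these coordinates, as in the Lagrangian proofs of uniqueness of Marchioro and Pulvirenti \cite{MP} and Loeper \cite{Lo}.
\end{itemize}
The idea of comparing the flows after a change of variables adapted to the geometry is due to Agrawal and Nahmod \cite{AN}. Their map is explicit in terms of the Riemann map. Ours comes from a paraproduct ansatz, in the spirit of \cite{GIP}.

We set $\mu(r)=r\log(e+1/r)$, and log-Lipschitz means having a modulus of continuity $C\mu$. We write $z=(x,y)$ for the points of a chart, $\HH=\{y>0\}$, $B_r=B(0,r)$ and $B_r^+=B_r\cap\HH$. For a map $\xi$, $\na\xi$ is the Jacobian matrix.

\subsection{Auxiliary elliptic problems}
Let $\Xc$ be the Hilbert space of those $\psi\in H^1_0(\widetilde\OM)$ which are constant on each island and for which $\|b^{-1/2}\na\psi\|_{L^2(\OM)}$ is finite. Its elements are extended by zero to $\R^2$.

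\begin{lemma}\label{lem-BS}
On a lake of class $\beta>0$, the space $C_c^\infty(\OM)+\operatorname{span}(\chi^k)$ is dense in $\Xc$. For $\om\in L^\infty(\OM)$ and $\gamma\in\R^N$, the only solution of \eqref{divcurl} with $\sqrt bv\in L^2$ is $v=b^{-1}\na^\perp\psi$, where $\psi\in\Xc$ is defined by
\begin{equation}\label{BS}
\int_\OM b^{-1}\na\psi\cdot\na\zeta=-\int b\om\,\zeta-\sum_k\gamma^k\zeta|_{\Cc^k}\qquad\forall\zeta\in\Xc .
\end{equation}
\end{lemma}

\begin{proof}
We argue as in \cite[Section 2.1]{LNP}. Let $\psi\in\Xc\cap H^1_0(\OM)$. Hardy's inequality $\int g^2s^{-a-2}ds\le4\int g'^2s^{-a}ds$, valid for $g(0)=0$ and $a\ge0$, applied on segments transverse to the shore, gives $b^{-1/2}\psi/d\in L^2$. So $\psi$ is approximated in $\Xc$ by cutting it off near the shore and mollifying. This proves the density. The first condition in \eqref{divcurl} says that $bv=\na^\perp\psi$ with $\psi\in\Xc$ \cite[Lemma 2.6]{LNP}. The other two are \eqref{BS} for $\zeta\in C_c^\infty(\OM)$ and for $\zeta=\chi^k$.
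\end{proof}

We shall use the following Schauder estimate of Terracini, Tortone and Vita.

\begin{proposition}[{\cite[Theorem 1.1]{TTV}}]\label{prop-TTV}
Let $a\ge0$ and $k\in\{0,1\}$. Let $c>0$ and $F$ be $C^{k,1/2}$, and let $g$ be $C^{1/2}$, on $\overline{B_2^+}$. If $w\in H^1(B_2^+,y^adz)$ satisfies
\[
\int_{B_2^+}y^a(c\na w+F)\cdot\na\zeta=\int_{B_2^+}y^ag\zeta\qquad\forall\zeta\in C_c^\infty(B_2),
\]
then $\|w\|_{C^{k+1,1/2}(B_1^+)}\le C(a,c)\big(\|w\|_{L^2(y^adz)}+\|F\|_{C^{k,1/2}}+\|g\|_{C^{1/2}}\big)$, and $(c\na w+F)\cdot e_2=0$ on $B_1\cap\{y=0\}$.
\end{proposition}

Given $z_0=(x_0,y_0)\in\HH$, put $\Bc_r=B(z_0,r)\cap\HH$ and $\|Z\|_r^2=\int_{\Bc_r}y^a|Z|^2\big/\int_{\Bc_r}y^a$. The measure $y^adz$ is doubling on these sets. We call a field $Z$ \emph{solenoidal in} $\Bc_r$ if $\int_{\Bc_r}y^aZ\cdot\na\zeta=0$ for all $\zeta\in C_c^\infty(B(z_0,r))$. If $Z$ is solenoidal and curl-free in $\Bc_r$, then
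\begin{equation}\label{Lip}
\sup_{\Bc_{r/2}}|\na Z|\le C(a)\,r^{-1}\|Z\|_r .
\end{equation}
Indeed, $Z$ is a gradient. At a point with $y<r/16$ we apply Proposition \ref{prop-TTV} with $k=1$, rescaled, and the weighted Poincar\'e inequality in the half-ball of centre $(x,0)$ and radius $r/4$. At the other points we use interior estimates in a ball of radius $r/32$.

\begin{lemma}\label{lem-Camp}
Let $U$ be continuous in $\Bc_{1/2}$, with $|U|+|\curl U|\le1$. Assume that for each $r\le1/2$ there is a field $F_r$ with $|F_r|\le r$ such that $U-F_r$ is solenoidal in $\Bc_r$. Then $\|U-U(z_0)\|_r\le C(a)\mu(r)$ for $r\le1/4$.
\end{lemma}

\begin{proof}
We use harmonic replacements, as in \cite{Wa}. The subspaces
\[
\mathcal G_1=\{\na\zeta:\zeta\in C_c^\infty(B(z_0,r))\},\qquad\mathcal G_2=\{y^{-a}\na^\perp\zeta:\zeta\in C_c^\infty(\Bc_r)\}
\]
of $L^2(\Bc_r,y^adz)$ are orthogonal. The projection of $U$ on $\overline{\mathcal G_1}$ equals that of $F_r$, so its norm $\|\cdot\|_r$ is at most $r$. By the Poincar\'e inequality on horizontal segments,
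\[
\Big|\int U\cdot\na^\perp\zeta\Big|\le\int|\zeta|\le2r\Big(\int_{\Bc_r}y^a\Big)^{1/2}\Big(\int y^{-a}|\pd_x\zeta|^2\Big)^{1/2}\qquad\forall\zeta\in C_c^\infty(\Bc_r),
\]
so the projection on $\overline{\mathcal G_2}$ has norm at most $2r$. Subtracting these two projections from $U$ gives a solenoidal and curl-free field $U^r$ with $\|U-U^r\|_r\le3r$.

By doubling, $\|U^r-U^{2r}\|_r\lesssim r$, and \eqref{Lip} gives $|\na(U^r-U^{2r})|\lesssim1$ in $\Bc_{r/2}$. Summing over dyadic radii, $|\na U^r|\lesssim\log(1/r)$ in $\Bc_{r/2}$. Hence the mean oscillation of $U$ on $\Bc_{r/2}$ is $O(\mu(r))$. The averages of $U$ converge to $U(z_0)$ and $\sum_{i\ge0}\mu(2^{-i}r)\lesssim\mu(r)$, so the lemma follows.
\end{proof}

The lemma and its proof remain valid for $a=0$ with full balls in place of the sets $\Bc_r$.

\subsection{The structure of the velocity}
In the rest of this section the lake is of class $1/2$. We call $v$ \emph{admissible} if it satisfies the first condition in \eqref{divcurl} and $\|\sqrt bv\|_{L^2}+\|\curl v\|_{L^\infty}\le1$. Implicit constants may depend on the lake and on the chart, but not on $v$.

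We attach a conformal chart $f$ to each point of $\overline\OM$. At an interior point, $f:\overline{B_2}\to\OM$ is a similarity centred at that point, and we put $a=0$, $c=b\circ f$. At a point of the $k$-th boundary curve, we apply the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Po} to a $C^{1,1/2}$ Jordan subdomain which agrees with $\OM$ near that point. This gives a conformal map $f\in C^{1,1/2}(\overline{B_2^+})$, with $f'\ne0$, onto a neighbourhood of the point in $\overline\OM$. It sends $0$ to the point and the diameter, and nothing else, to the shore. Since $(d\circ f)/y=\int_0^1\pd_y(d\circ f)(x,sy)\,ds$, we have $b\circ f=y^ac$ with $a=a_k$ and a new positive function $c\in C^{1/2}(\overline{B_2^+})$.

In both cases we set
\[
V=(\na f)^T\,v\circ f,\qquad u=(\na f)^{-1}\,v\circ f=|f'|^{-2}V .
\]
Thus $u$ is the velocity of the particles in the chart.

\begin{proposition}\label{prop-struct}
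For each chart there is $\xi\in C_c^{1,1/2}(\R^2;\R^2)$ such that, for every admissible $v$, we have $\|u\|_{C^{1/2}}\lesssim1$ and
\begin{equation}\label{struct}
\big|u(z_1)-u(z_0)-\big(\na\xi(z_1)-\na\xi(z_0)\big)u(z_0)\big|\lesssim\mu(|z_1-z_0|)
\end{equation}
on the part of the chart contained in $B_{1/16}$. In a boundary chart, $u_2=0$ on $\{y=0\}$.
\end{proposition}

\begin{proof}
We treat a boundary chart first.

\emph{Step 1: Schauder estimates.} By conformal invariance, $|\curl V|\lesssim1$ and $\int y^acV\cdot\na\zeta=0$ for $\zeta\in C_c^\infty(B_2)$. Write $V=W+\na w$, where $W=\na^\perp\Delta^{-1}(\mathbf 1_{B_2^+}\curl V)$ is given by the Biot--Savart law of the plane. Proposition \ref{prop-TTV} with $k=0$ and $F=cW$ gives
\begin{equation}\label{Vhol}
\|V\|_{C^{1/2}(B_1^+)}\lesssim1,\qquad|V_2|\lesssim y^{1/2}\ \text{ in }B_1^+ .
\end{equation}
Let $l=\log c$. By the Lax--Milgram lemma and Proposition \ref{prop-TTV} with $k=1$, there is $q\in C^{2,1/2}(\overline{B_1^+})$ with
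\begin{equation}\label{eq-q}
\Delta q+\frac ay\pd_yq=l,\qquad\pd_yq|_{y=0}=0 .
\end{equation}
The function $m=\pd_yq/y$ is $C^{1/2}$ and equals $\pd_y^2q$ on $\{y=0\}$. Neither $q$ nor $m$ depends on $v$.

\emph{Step 2: a corrected field.} Fix $z_0\in B^+_{1/16}$ and mark the values at $z_0$ by a superscript $0$. We claim that, up to a bounded factor, the field
\[
U=V+(\na^2q)V^0-m^0V_2^0e_2
\]
satisfies the hypotheses of Lemma \ref{lem-Camp}. Clearly $\curl U=\curl V$. Next,
\[
U=\frac c{c^0}V+V_1^0E_1+V_2^0E_2+F,
\]
where
\begin{gather*}
E_1=\na\pd_xq-(l-l^0)e_1,\qquad E_2=\na\pd_yq-(l-l^0+m^0)e_2,\\
F=(l-l^0)V^0-(e^{l-l^0}-1)V .
\end{gather*}
Since $l$ and $V$ are $C^{1/2}$, we have $|F(z)|\lesssim|z-z_0|$. The field $cV$ is solenoidal. So is $E_1$, as we see by testing \eqref{eq-q} with $y^a\pd_x\zeta$. It remains to treat $V_2^0E_2$ in $\Bc_r$.

If $r\ge y_0/2$, we compare with the point $(x_0,0)$, where $\pd_x\pd_yq=0$ and $\pd_y^2q=m$. This gives $|E_2|\lesssim r^{1/2}$, so that $|V_2^0E_2|\lesssim r$ by \eqref{Vhol}. If $r<y_0/2$, we differentiate \eqref{eq-q} in $y$ to get
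\[
g:=y^{-a}\dv(y^aV_2^0E_2)=\frac{aV_2^0}y\,(m-m^0-l+l^0),\qquad|g|\lesssim(r/y_0)^{1/2}\le1 .
\]
Then $V_2^0E_2-e_1\int_{x_0}^xg(s,y)\,ds$ is solenoidal in the disc $\Bc_r$, and the last term is $O(r)$. This proves the claim.

\emph{Step 3: the increments of $V$.} Let
\[
R(z_0,z)=V(z)-V(z_0)+\big(\na^2q(z)-\na^2q(z_0)\big)V(z_0)=U(z)-U(z_0).
\]
Lemma \ref{lem-Camp} gives $\|R(z_0,\cdot)\|_r\lesssim\mu(r)$. For $z_1\in B_{1/16}^+$ and $r=|z_1-z_0|$ we have the identity
\[
R(z_0,z_1)=R(z_0,z)-R(z_1,z)+\big(\na^2q(z)-\na^2q(z_1)\big)\big(V(z_1)-V(z_0)\big).
\]
We average it for the measure $y^adz$ over $B(z_0,r)\cap\HH\subset B(z_1,2r)\cap\HH$. The last term is $O(r)$, so $|R(z_0,z_1)|\lesssim\mu(r)$.

\emph{Step 4: the conformal factor.} Let $P$ be the real part of a holomorphic primitive of $\log f'$. Then $\na P$ is harmonic and $C^{1/2}$, and $u=e^{-2\pd_xP}V$. Write $[g]=g(z_1)-g(z_0)$. Products of two increments are $O(r)$, so Step 3 gives
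\[
[u]=-[\na^2q]u^0-2[\pd_xP]u^0+O(\mu(r)).
\]
With $\xi=-\na q-2Pe_1$, this means that $|[u]-[\na\xi]u^0|\lesssim\mu(r)+|u_2^0|\,|[\na P]|$. By harmonicity $|[\na P]|\lesssim\min(r^{1/2},ry_0^{-1/2})$, while $|u_2^0|\lesssim y_0^{1/2}$. This proves \eqref{struct}. Finally we extend $\xi$ from $B_{1/16}^+$ to the plane.

In an interior chart we solve $\Delta q=l$, use the classical Schauder estimates, and take $U=V+(\na^2q)V^0$. Then $U-F$ is divergence-free, with the same $F$. Step 3 is unchanged, and $\xi=-\na q$ works because $|f'|$ is constant.
\end{proof}

\subsection{A change of variables}

\begin{lemma}\label{lem-para}
Let $\xi\in C_c^{1,1/2}(\R^2;\R^2)$. There is a $C^{1,1/2}$ diffeomorphism $\theta$ of $\R^2$ with $|\na\theta-I|\le1/2$ such that, for $r=|z_1-z_0|\le1$,
\[
\big|\na\theta(z_1)-\na\theta(z_0)+\na\theta(z_0)\big(\na\xi(z_1)-\na\xi(z_0)\big)\big|\lesssim\mu(r).
\]
\end{lemma}

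\begin{proof}
Let $M_j$ be the convolution with an even mollifier at scale $2^{-j}$, and $\xi_j=M_{j+1}\xi-M_j\xi$. Then $|\na^i\xi_j|\lesssim2^{j(i-3/2)}$ for $i=0,1,2$. For a bounded continuous matrix field $A$, put
\[
\mathcal L A=\sum_{j\ge J}(M_jA)\xi_j .
\]
The first and second derivatives of the $j$-th term are $O(2^{-j/2}\|A\|_\infty)$ and $O(2^{j/2}\|A\|_\infty)$. Hence $\|\na\mathcal LA\|_\infty\lesssim2^{-J/2}\|A\|_\infty$ and $\|\na\mathcal LA\|_{C^{1/2}}\lesssim\|A\|_\infty$. For $J$ large, the equation $A=I-\na\mathcal LA$ therefore has a solution with $|A-I|\le1/2$, and this solution is $C^{1/2}$. We set $\theta=\mathrm{id}-\mathcal LA$, so that $\na\theta=A$ and
\[
A+A(z_0)\na\xi=I+A(z_0)\na M_J\xi-\sum_{j\ge J}C_j,\qquad C_j=\na\big((M_jA-A(z_0))\xi_j\big).
\]
In $B(z_0,r)$ we have $|M_jA-A(z_0)|\lesssim2^{-j/2}+r^{1/2}$, and $|\na^iM_jA|\lesssim2^{j(i-1/2)}$ for $i=1,2$. So $|\na C_j|\lesssim1$ if $2^{-j}\ge r$, and $|C_j|\lesssim r^{1/2}2^{-j/2}$ otherwise. The increments of the $C_j$ thus add up to $O(\mu(r))$.
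\end{proof}

\begin{proposition}\label{prop-Theta}
There is a $C^1$ map $\Theta$ from $\overline\OM$ to a Euclidean space such that $|\Theta(x)-\Theta(x')|$ is comparable to $|x-x'|$, and $(v\cdot\na)\Theta$ is log-Lipschitz on $\overline\OM$, uniformly for admissible $v$.
\end{proposition}

\begin{proof}
In a chart $f$, take $\xi$ and $\theta$ as above. In the notation of the proof of Proposition \ref{prop-struct},
\[
[\na\theta\,u]=[\na\theta]u^0+\na\theta(z_0)[u]+O(r)=O(\mu(r)),
\]
because the two terms containing $[\na\xi]$ cancel. So the derivative along $v$ of the bi-Lipschitz map $\vartheta=\theta\circ f^{-1}$ is log-Lipschitz. The same is then true for any smooth function of $\vartheta$. Choose $\eta\in C_c^\infty(\theta(B_{1/16}))$ equal to one on $\theta(B_{1/32})$, and extend $\eta(\vartheta)$ and $\eta(\vartheta)\vartheta$ by zero to $\overline\OM$. Finitely many charts, restricted to $B_{1/32}$, cover $\overline\OM$, and we let $\Theta$ be the list of the corresponding functions. It is injective and locally bi-Lipschitz, hence bi-Lipschitz by compactness.
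\end{proof}

\subsection{Uniqueness of a global weak solution}\label{sec-uniq}
We now prove Theorem \ref{thm-WP}. Let $(v,\om)$ be a global weak solution. A fixed multiple of $v(t)$ is admissible for every $t$.

\medskip
\noindent\emph{The flow.} By Proposition \ref{prop-struct}, $v$ is bounded and $|v\cdot\na d|\lesssim d^{1/2}$. Cutting off a test function at distance $\e$ from the shore thus produces an error $O(\e^{1/2})$ in \eqref{transport}. So \eqref{transport} holds for all $\zeta\in C_c^\infty([0,\infty)\times\R^2)$. Hence $b$ and $b(\om+\|\om\|_\infty)$ are nonnegative solutions of the continuity equation in $\R^2$ with the bounded field $v$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, such solutions are the time marginals of measures carried by integral curves of $v$. These curves necessarily stay in $\overline\OM$. By Proposition \ref{prop-Theta} and Osgood's lemma, at most one such curve starts from each point. We obtain a flow $X_t$, defined almost everywhere, such that
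\begin{equation}\label{push}
(X_t)_\#(b\,dx)=b\,dx,\qquad(X_t)_\#(b\om^0dx)=b\om(t)\,dx .
\end{equation}
The curves are also unique backward in time, so $\om(t)\circ X_t=\om^0$.

\medskip
\noindent\emph{Uniqueness.} Take two solutions with the same data, with flows $X^1,X^2$, and set
\[
Q(t)=\int_\OM|\Theta(X_t^1)-\Theta(X_t^2)|^2\,b\,dx,\qquad E(t)=\|\sqrt b\,(v^1-v^2)(t)\|_{L^2} .
\]
The difference $\psi\in H^1(\R^2)$ of the stream functions satisfies $\|\na\psi\|_{L^2}\lesssim E$, since $b$ is bounded. If $g$ is the maximal function of $|\na\psi|$, then $|\psi(x)-\psi(x')|\lesssim|x-x'|(g(x)+g(x'))$ for $x,x'$ outside a null set. By \eqref{BS} and \eqref{push},
\[
E^2=-\int b\om^0\big(\psi(X_t^1)-\psi(X_t^2)\big)\lesssim Q^{1/2}\|\sqrt b\,g\|_{L^2}\lesssim Q^{1/2}E .
\]
So $E^2\lesssim Q$. On the other hand, Proposition \ref{prop-Theta} gives
\[
\Big|\frac d{dt}\big(\Theta(X^1_t)-\Theta(X^2_t)\big)\Big|\lesssim\mu(|X_t^1-X_t^2|)+|v^1-v^2|(t,X_t^2).
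\]
Since $r\mu(r)\lesssim\mu(r^2)$ and $\mu$ is concave, Jensen's inequality yields $Q'\lesssim\mu(Q)+Q^{1/2}E\lesssim\mu(Q)$. As $Q(0)=0$, Osgood's lemma gives $Q\equiv0$, and the two solutions coincide. \qed

\section{Proof of the convergence}\label{sec-conv}

The compactness argument follows \cite[Section 3]{LNP}. We arrange it so as to obtain uniformity in time. In view of Section \ref{sec-sharp}, the limit $(\OM,b)$ of the lakes $(\OM_n,b_n)$ is for the moment only assumed to be of class $\beta$ for some $\beta>0$.

\subsection{Stream functions}

\begin{lemma}\label{lem-static}
Let $\om_n$ be bounded in $L^\infty(D)$, with $b_n\om_n\rightharpoonup m$ in $L^2(D)$, and let $\gamma_n\to\gamma$. Let $\psi_n$ be the associated stream functions on $(\OM_n,b_n)$. Then $b_n^{-1/2}\na\psi_n\to b^{-1/2}\na\psi$ in $L^2(D)$, where $\psi\in\Xc$ solves \eqref{BS} with $\int_Dm\zeta$ in place of $\int b\om\zeta$.
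\end{lemma}

\begin{proof}
Let $c_n^k$ be the value of $\psi_n$ on $\Cc_n^k$. This island is connected and its diameter is bounded below, so its projection on a suitable line contains a segment of fixed length. Integrating along the perpendicular lines gives $|c_n^k|\lesssim\|\na\psi_n\|_{L^2}$. The identity
\begin{equation}\label{energy}
\int_{\OM_n}b_n^{-1}|\na\psi_n|^2=-\int_Db_n\om_n\psi_n-\sum_k\gamma_n^kc_n^k
\end{equation}
then shows that $b_n^{-1/2}\na\psi_n$ is bounded in $L^2$. Along a subsequence, $\psi_n\rightharpoonup\psi$ in $H^1_0(D)$ and $c_n^k\to c^k$.

For large $n$ we have $\psi_n-\sum c_n^k\chi^k\in H^1_0(\OM_n)$. The complements of the $\OM_n$ converge in the Hausdorff sense and have a bounded number of components. By \v Sver\'ak's theorem \cite{Sv} (see \cite[Appendix B]{LNP}), weak limits of elements of $H_0^1(\OM_n)$ then lie in $H^1_0(\OM)$. So $\psi-\sum c^k\chi^k\in H_0^1(\OM)$.

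On compact subsets of $\OM$, $b_n^{-1}\to b^{-1}$ boundedly and in measure. Hence $b_n^{-1/2}\na\psi_n\rightharpoonup b^{-1/2}\na\psi$ in $L^2(\OM)$, and $\psi\in\Xc$. For the same reason we can pass to the limit in the equation when $\zeta\in C_c^\infty(\OM)+\operatorname{span}(\chi^k)$. By Lemma \ref{lem-BS} this identifies $\psi$. Finally, the right-hand side of \eqref{energy} converges to $\int_\OM b^{-1}|\na\psi|^2$, so the convergence is strong in $L^2(D)$.
\end{proof}

\subsection{Passing to the limit in the lake equations}

\begin{proposition}\label{prop-compact}
Under \eqref{data}, a subsequence of $(v_n,\om_n)$ converges in the sense of \eqref{conv} to a global weak solution on $(\OM,b)$ with data $(\om^0,\gamma)$. Moreover $b_n\om_n(t_n)\rightharpoonup b\om(t)$ whenever $t_n\to t$.
\end{proposition}

\begin{proof}
By Section \ref{sec-uniq}, $\om_n$ is uniformly bounded and $\pd_t(b_n\om_n)=-\dv(\om_n\na^\perp\psi_n)$ in $\R_+\times\R^2$. By \eqref{energy}, the right-hand side is bounded in $L^\infty(\R_+;H^{-1})$. After extraction, $\om_n\rightharpoonup\om$ weakly-$*$ in $L^\infty(\R_+\times\OM)$, and by Ascoli's theorem there is a weakly continuous $m$ such that $b_n\om_n(t_n)\rightharpoonup m(t)$ in $L^2(D)$ whenever $t_n\to t$. In $\OM$ we have $m=b\om$.

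Lemma \ref{lem-static}, applied along all such sequences $t_n$, shows that $b_n^{-1/2}\na\psi_n\to b^{-1/2}\na\psi$ in $C([0,T];L^2(D))$. Consequently $\pd_tm=-\dv(\om\na^\perp\psi)$. The flux vanishes outside $\OM$, and so does $m(0)=b\om^0$. Since $|\pd\OM|=0$, it follows that $m(t)=0$ outside $\OM$. Thus $\psi$ solves \eqref{BS}, and $(b^{-1}\na^\perp\psi,\om)$ is a global weak solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
By Theorem \ref{thm-WP} the limit in Proposition \ref{prop-compact} is unique, so the whole sequence converges. If $t_n\to t$, then $\sqrt{b_n}\om_n(t_n)\rightharpoonup\sqrt b\,\om(t)$ in $L^2(\OM)$. The $L^2(D)$ norms of both sides are conserved in time. If they converge at $t=0$, the convergence is therefore strong.
\end{proof}

\section{Lakes below the threshold}\label{sec-sharp}

We turn to Theorem \ref{thm-sharp}, and first describe the mechanism. A current along a wavy wall is delayed by an amount quadratic in the slope; this is the Stokes drift. A rough patch of length $\tau$, wavelength $h$ and slope $\delta$ thus shears the fluid at distance $h$ from the wall by a factor $\delta^2\tau/h$, which can be large when $\beta<1/2$. We place thin layers of oscillating vorticity at distances $h_n\to0$ from the shore, and a current carries the $n$-th layer over the $n$-th patch at a time $t_n\to0$. Left alone, a layer creates almost no velocity. If it has received a suitable small vertical displacement, the shear turns this into a much larger horizontal one. The layer then creates a velocity which displaces the $(n-1)$-th layer in the same way. A perturbation of an arbitrarily small layer thus reaches the largest one.

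The interaction within a layer is an echo of the kind known for shear flows, see \cite{BeM}. The scheme of seeding a cascade at its finest scale, and letting that scale go to zero, is used with unbounded vorticity by Choi \cite{Choi} and by Hou, Qin, Song and Zhang \cite{HQSZ}. There the amplification comes from unstable vortices of growing strength. Here it comes from the topography.

\subsection{The lakes and the data}

\noindent\emph{Scales.} We set
\begin{equation}\label{scales}
\begin{gathered}
\e_n=e^{-n^2},\qquad h_n=(\e_1\cdots\e_n)^2,\qquad t_n=\e_n^{10},\qquad\tau_n=\e_n^{20},\qquad w_n=\e_n^{-17}h_n,\\
\ell_n=\frac{h_nh_{n-1}}{w_{n-1}}=\e_{n-1}^{17}h_n,\quad\delta_n^2=\frac{w_{n-1}}{\tau_n},\quad B_n=\frac{\e_n\ell_n}{t_n-t_{n+1}},\quad A_n=\frac{B_{n-1}w_{n-1}h_{n-1}}{\e_nh_n^2w_n}.
\end{gathered}
\end{equation}
The $n$-th layer will have height $h_n$, width $w_n$, amplitude $A_n$ and vertical wavelength $\ell_n$. The velocity that displaces it will have size $B_n$.

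We use the indices $n_0\le n\le j$, where $n_0$ is large and fixed and $j\to\infty$, and a parameter $\lambda\in\{0,1\}$ which switches the perturbation on or off. In this section the constants in $\lesssim$ and $O(\cdot)$ do not depend on $n,n_0,j,\lambda$. We write $X\lap X'$ if $X\le e^{Cn}X'$ with such a constant $C$. The ratios $\e_{n\pm1}/\e_n$ and $\log(1/h_n)\lesssim n^3$ are $\lap1$, and $h_n$ is eventually smaller than any given power of $\e_n$. In particular,
\begin{equation}\label{sizes}
A_n\lap\e_n,\qquad w_{n-1}=h_n^{1-o(1)},\qquad\delta_n=h_n^{1/2-o(1)} .
\end{equation}

\medskip
\noindent\emph{Roughness.} Fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=2$, and define on $\HH$
\[
P_n(z)=\delta_n\chi_n(x)\,e^{-y/h_n}\cos(x/h_n),\qquad\chi_n(x)=\chi\Big(\frac{x-t_n}{\tau_n}\Big).
\]
Let $p_n$ be the bounded harmonic function with the same boundary values as $P_n$, and $p=\sum_{n=n_0}^jp_n$. The boundary values of $p_n$ have $C^\beta$ norm $O(\delta_nh_n^{-\beta})$, which is summable for every $\beta<1/2$. By harmonicity, $|p|+y|\na p|$ is as small as we wish if $n_0$ is large. Consider the convex sets
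\[
R_n=\{x\le t_{n-1}-\tau_{n-1},\ y\ge h_n/2\},\qquad R_n^-=R_n\cap\{x\le t_n-\tau_n\}.
\]
On $R_n$, the $P_m$ with $m<n$ vanish, and those with $m>n$ carry a factor $e^{-y/h_m}\le\exp(-\e_m^{-2}/2)$. Since $\sum\delta_m/\tau_m<\infty$, Lemma \ref{lem-Poisson} gives
\begin{equation}\label{pP}
y^{-1}|p-P_n|+|\na(p-P_n)|+y|\na^2(p-P_n)|\lesssim1\ \text{ on }R_n,\qquad P_n=0\ \text{ on }R_n^- .
\end{equation}

\medskip
\noindent\emph{The lakes.} The map $\mathcal T(z)=(z-2i)/(z+2i)$ sends $\HH$ onto the unit disc $\DD$. Put $\kappa_0=|\mathcal T'|^{-2}=|z+2i|^4/16$. We define the lake $(\OM_j,b_j)$ by
\[
\OM_j=f(\HH),\qquad b_j\circ f=\sigma^{-2},\qquad\text{and we set }\kappa=|f'|^{-2},
\]
where $f$ and $\sigma$ are as follows.
\begin{itemize}
\item[(I)] $\sigma=1$ and $f=F\circ\mathcal T$. Here $F(0)=0$, $F'=e^{-g/2}$, and $g$ is holomorphic in $\DD$ with $\operatorname{Re}g=p\circ\mathcal T^{-1}$, $\operatorname{Im}g(0)=0$. Thus $\kappa=\kappa_0e^p$.
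\item[(II)] $\sigma=1+p$ and $f=\mathcal T$. Thus $\kappa=\kappa_0$.
\end{itemize}
Harmonic conjugation is bounded on $C^\beta$, so $g$ is uniformly small and converges in $C^\beta(\overline\DD)$ as $j\to\infty$, for all $\beta<1/2$. In particular $|F'-1|\le1/2$, and $F$ is bi-Lipschitz. For finite $j$ these lakes are $C^\infty$. They converge in the sense of Definition \ref{def-conv} to the lake $(\OM,b)$ given by $j=\infty$, which has the regularity stated in Theorem \ref{thm-sharp}.

\medskip
\noindent\emph{The equations in $\HH$.} Let $\psi$ be the stream function of a solution and $\phi=\sigma\,\psi\circ f$. Since $\sigma$ is harmonic, $\dv(\sigma^2\na(\phi/\sigma))=\sigma\Delta\phi$. The Biot--Savart law and the equation of the trajectories become
\begin{equation}\label{system}
\Delta\phi=\varrho:=\frac{\om\circ f}{\kappa\sigma^3},\qquad\phi|_{y=0}=0,\qquad u:=\na^\perp\phi,\qquad\dot z=\kappa\,(\sigma u-\phi\na^\perp\sigma).
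\end{equation}
So $u=\int K(\cdot,z')\varrho(z')\,dz'$, where $K$ is the kernel of the half-plane (Appendix \ref{app}). The flow $Z_t$ of \eqref{system} transports $\om\circ f$ and preserves $dz/(\kappa\sigma^2)$. In terms of $x$ and $Y=y/\sigma$, the trajectories obey
\begin{equation}\label{xY}
\begin{aligned}
\dot x&=\kappa\big((\sigma-y\pd_y\sigma)u_1+(yu_1+\phi)\pd_y\sigma\big),\\
\dot Y&=\kappa\sigma^{-1}\big((\sigma-y\pd_y\sigma)u_2-(yu_1+\phi)\pd_x\sigma\big).
\end{aligned}
\end{equation}

\medskip
\noindent\emph{The data.} The profile of the drift will turn out to be
\[
S(\eta)=-\tfrac12e^{-2\eta}\ \text{ in case (I)},\qquad S(\eta)=-(1+2\eta+2\eta^2)e^{-2\eta}\ \text{ in case (II)}.
\]
In both cases $|S|<1$ and $S'>0$ for $\eta>0$. Fix $\alpha,\tilde\alpha\in C_c^\infty\big((S(1),S(2))\big)$ with $\int\alpha=2$ and $\tilde\alpha=1$ near $\supp\alpha$. Writing $\eta=y/h_n$, we set
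\begin{gather*}
s_n(z)=x+w_{n-1}S(\eta),\qquad r_n(z)=\e_nh_{n-1}S'(\eta)e^{-\eta}\sin(x/h_n),\\
G_n(z)=-A_n\,\alpha(x/w_n)\,\tilde\alpha(S(\eta))\,\eta^{-1}e^{\eta}\sin(x/h_n).
\end{gather*}
Let $\lambda_n=\lambda$ for $n<j$, let $\lambda_j=0$, and put
\[
\varrho_n=G_n\sin\Big(\frac{s_n-(\lambda-\lambda_n)r_n}{h_{n-1}}\Big),\qquad\phi_n=-\frac{\ell_n^2}{S'(\eta)^2}\,\varrho_n .
\]
Only the last layer, $n=j$, depends on $\lambda$. The $\ell_n$-neighbourhood of $\supp\phi_n$ lies in $Q_n=[-w_n,w_n]\times[h_n,2h_n]$. We have $\pd_ys_n/h_{n-1}=S'(\eta)/\ell_n$, while every other differentiation costs at most $C/h_n$. Therefore
\begin{equation}\label{phin}
|\na\phi_n|\lesssim A_n\ell_n,\qquad|\varrho_n|\lesssim A_n,\qquad|\Delta\phi_n-\varrho_n|\lesssim A_n\ell_n/h_n .
\end{equation}
The current is created by a fixed function $\varrho_*\in C_c^\infty(B(i,1/4))$, even in $x$, such that $\int K(0,z')\varrho_*(z')\,dz'=e_1$. We define the initial vorticity $\om^0_{j,\lambda}$ by
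\[
\varrho(0)=\varrho_*+\sum_{n=n_0}^j\Delta\phi_n .
\]
For $j=\infty$ this formula defines $\om^0$. It does not depend on $\lambda$, and it is continuous on $\overline\OM$ because $A_n\to0$. For each $\lambda$, the data $\om^0_{j,\lambda}$ converge to $\om^0$ in the sense of \eqref{data}.

\subsection{A priori estimates}
From now on $j$ is finite and $0\le t\le2t_{n_0-1}$. Since $\om$ is transported, $|\varrho|\lesssim|z+2i|^{-4}$. So $u$ is bounded and log-Lipschitz, uniformly, and
\begin{equation}\label{apriori}
|\phi|\lesssim y,\qquad|u_2|+|u_1+\phi/y|\lesssim\mu(y).
\end{equation}
On bounded sets the particles have bounded speed, and $|\dot Y|\lesssim\mu(Y)$ by \eqref{xY}. Hence, for $t\le2t_{n-2}$, all the layers of index $m\ge n$ stay in $\{y\le3h_n\}$, and the particles issued from $Q_n$ satisfy
\begin{equation}\label{height}
Y(t)=Y(0)\big(1+O(n^3t)\big),\qquad h_n/2\le y\le3h_n .
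\end{equation}

We split $u=u^*+\sum_nu^n$ according to the origin of the vorticity:
\begin{equation}\label{un}
u^n(t,z)=\int K(z,Z_t(z'))\,W_t(z')\,\Delta\phi_n(z')\,dz',\qquad W_t=\frac{\sigma}{\sigma\circ Z_t},
\end{equation}
and likewise for $u^*$, with $\varrho_*$ in place of $\Delta\phi_n$. On the support of $\varrho_*$ we have $|Z_t-\mathrm{id}|+|W_t-1|\lesssim t$. So $u^*(t)-u^*(0)=O(t)$ in $C^1(\{y\le1/4\})$. As $u_1^*(0)$ is even in $x$ and $\dv u^*=0$, we get in this strip
\begin{equation}\label{ustar}
|\pd_xu_1^*|+|u_2^*|/y\lesssim t+|x| .
\end{equation}

The layers travel with the point $x_*(t)$ defined by
\[
\dot x_*=V(t):=(\kappa_0u_1)(t,x_*,0),\qquad x_*(0)=0 .
\]
By Lemma \ref{lem-K}(i), $V=1+O(t+h_{n_0})$, so $|V-1|\le1/10$. For $n\ge n_0-1$ we define the times $T_n^\pm\le2t_n$ by
\[
x_*(T_n^\pm)=t_n\pm2\tau_n .
\]
They are ordered as $T_{n+1}^+<T_n^-<T_n^+$. The $n$-th layer will cross its patch during $[T_n^-,T_n^+]$.

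\subsection{A layer before its patch}

\begin{lemma}\label{lem-before}
Let $n_0\le n\le j$. For $t\le T_{n-1}^-$ we have $V=1+O(t+h_n)$, and a particle located in $R_n$ with $y\le3h_n$ and $|x-x_*|\le3w_{n-1}$ satisfies
\begin{equation}\label{xdot}
\dot x=q_n(z)V(t)+O\big(n^3h_n+t|x-x_*|\big),
\end{equation}
where $q_n=e^{P_n}$ in case {\rm(I)} and $q_n=1+P_n-y\pd_yP_n$ in case {\rm(II)}. For $t\le T_n^-$ we have $Z_t(Q_n)\subset R_n^-$ and
\begin{align}
|Z_t(z)-z-x_*(t)e_1|&\lap th_n+t^2w_n\lap\e_n^3h_n&&\text{for }z\in Q_n,\label{disp}\\
|u^n|&\lap A_n\ell_n&&\text{in }\HH,\label{quiet}\\
|u^n|+|\na u^n|&\le\e_n^{1/2}\,t&&\text{in }\{y\le h_n/8\}.\label{strain}
\end{align}
\end{lemma}

\begin{proof}
We argue by increasing induction on $n$. We only use \eqref{strain} for the indices $m<n$, so that the constants do not accumulate.

\emph{The trajectories.} For $t\le T_{n-1}^-$ and $y\le3h_n$, the field $\sum_{m<n}u^m$ is $O(t)$ in $C^1$, and $\sum_{m\ge n}u^m=O(h_n)$ by Lemma \ref{lem-K}(i). This gives the estimate of $V$. Together with \eqref{ustar} and $\pd_x\kappa_0=O(|x|)$, it also gives
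\[
(\kappa_0u_1)(t,x,0)-V(t)=O\big(h_n+(t+|x-x_*|)\,|x-x_*|\big).
\]
Going from $(x,0)$ to $(x,y)$ costs $O(n^3h_n)$, and $w_{n-1}^2\le h_n$. So \eqref{xdot} follows from \eqref{xY}, \eqref{pP} and \eqref{apriori}.

In $R_n^-$ we have $q_n=1$ and $|\dot y|\lesssim n^3h_n$. For $t\le T_n^-$, a particle issued from $Q_n$ is in $R_n^-$ as long as $|x-x_*|\le2w_n$, because $2w_n\le\tau_n$. Integrating \eqref{xdot} gives \eqref{disp} during that time. By continuity, \eqref{disp} holds up to $T_n^-$.

\emph{Proof of \eqref{quiet}.} By \eqref{pP} and \eqref{apriori}, the functions $\kappa$, $\sigma$ and $\phi\na\sigma$ are uniformly Lipschitz on $R_n^-\cap\{|z|\le1\}$. The vector field in \eqref{system} is therefore log-Lipschitz there. Since $t\log(1/\ell_n)$ is small, $|Z_t(z'+e)-Z_t(z')|\le2\ell_n$ for $z'\in\supp\phi_n$ and $|e|\le\ell_n$. Fix $z$ and put $\Phi(z')=K(z,Z_t(z'))W_t(z')$. Lemma \ref{lem-K}(ii) gives
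\[
\int_{\supp\phi_n}|\Phi(z'+e)-\Phi(z')|\,dz'\lap\ell_n\qquad\text{for }|e|\le\ell_n .
\]
If $\bar\Phi$ is the mollification of $\Phi$ at scale $\ell_n$, then by \eqref{phin}
\[
|u^n(t,z)|=\Big|\int\Delta\phi_n\,(\Phi-\bar\Phi)-\int\na\phi_n\cdot\na\bar\Phi\Big|\lap A_n\ell_n .
\]

\emph{Proof of \eqref{strain}.} We claim that $|u^n|\lap A_nth_n$ for $y\le h_n/4$. If $t\ge\ell_n/h_n$, this follows from \eqref{quiet}. Otherwise $tw_n\lap h_n$, and the displacement in \eqref{disp} is $\lap th_n$. We compare \eqref{un} with
\[
\int K(z,z'+x_*e_1)\Delta\phi_n(z')\,dz'=\na^\perp\phi_n(z-x_*e_1)=0 .
\]
We have $|W_t-1|\lesssim t$. On the strip $h_n/2\le y'\le3h_n$, both $|K(z,z')|/h_n$ and $|\na_{z'}K(z,z')|$ are $O(|z-z'|^{-2})$, and the integral of $|z-z'|^{-2}$ is $O(1)$. This proves the claim. Finally, $u^n$ extends by reflection to a harmonic field in $|y|<h_n/2$. So $|\na u^n|\lap A_nt$ for $y\le h_n/8$, and \eqref{strain} follows from \eqref{sizes} when $n_0$ is large.
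\end{proof}

\subsection{The crossing of a patch}
For $z\in Q_n$, let $Y_n(z)$ be the value of $Y$ at time $T_n^-$ on the trajectory issued from $z$. Let $X_t$ be the first component of $Z_t$.

\begin{lemma}\label{lem-cross}
For $z=(x,y)\in Q_n$ and $T_n^+\le t\le T_{n-1}^-$,
\[
X_t(z)-x_*(t)=x+w_{n-1}S\big(Y_n(z)/h_n\big)+O(h_n).
\]
\end{lemma}

\begin{proof}
As long as $t\le T_{n-1}^-$ and $|X_t-x_*|\le3w_{n-1}$, the particle is in $R_n$ and \eqref{xdot} applies. In particular its abscissa, which we call $x'$, can serve as a parameter. We divide \eqref{xdot} by $q_n$ and integrate. Since $t_{n-1}^2w_{n-1}=\e_{n-1}^3h_{n-1}\le h_n$, we obtain
\begin{equation}\label{delay}
X_t-x_*(t)=x+\int_x^{X_t}(1-q_n^{-1})\,dx'+O(h_n).
\end{equation}

The integrand vanishes except above the support of $\chi_n$, where the particle can only be during $[T_n^-,T_n^+]$. There $H=Y/h_n$ satisfies $|dH/dx'|\lesssim n^3$, so $H=Y_n(z)/h_n+O(n^3\tau_n)$. Put $\vartheta=\delta_n\chi_n(x')\cos(x'/h_n)$. In case (I) we have $q_n=\exp(\vartheta e^{-H})$. In case (II), $q_n=1+\vartheta(1+\eta)e^{-\eta}$, where the current height of the particle, divided by $h_n$, is
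\[
\eta=H\sigma=H+\vartheta He^{-H}+O(\delta_n^2).
\]
Here we used \eqref{pP} and $h_n\le\delta_n^2$. Hence $q_n=1+\vartheta(1+H)e^{-H}-\vartheta^2H^2e^{-2H}+O(\delta_n^3)$. In both cases, with a smooth function $c_1$,
\[
1-q_n^{-1}=c_1(H)\vartheta+S(H)\vartheta^2+O(\delta_n^3).
\]

We write $\vartheta^2=\frac12\delta_n^2\chi_n^2(1+\cos(2x'/h_n))$. After one integration by parts, the oscillating terms contribute $O(\delta_nh_n)$ to \eqref{delay}. The remainder contributes $O(\delta_nw_{n-1})$. Freezing $H$ in the main term costs $O(n^3\tau_nw_{n-1})$. All these errors are $O(h_n)$. The integral in \eqref{delay} is thus
\[
\frac{\delta_n^2}2\,S\big(Y_n(z)/h_n\big)\int_x^{X_t}\chi_n^2\,dx'+O(h_n).
\]
As $\frac12\delta_n^2\int_\R\chi_n^2=w_{n-1}$ and $|S|<1$, we find $|X_t-x_*|\le2w_{n-1}$. By continuity the computation is valid up to $T_{n-1}^-$. For $t\ge T_n^+$ the whole patch has been crossed, and the lemma follows.
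\end{proof}

\subsection{The velocity created after the crossing}
The property that we shall pass from one layer to the next is
\begin{equation}\label{In}
\big|Y_n(z)-y-\lambda_n\e_n\ell_ne^{-y/h_n}\sin(x/h_n)\big|\le\e_n^{3/2}\ell_n\qquad\forall z\in\supp\phi_n .
\end{equation}

\begin{lemma}\label{lem-emit}
Assume \eqref{In} for some $n$, and write $h=h_{n-1}$. For $T_n^+\le t\le T_{n-1}^-$ and $h/2\le\bar y\le3h$,
\[
u_2^n(t,x_*+\bar x,\bar y)=\lambda B_{n-1}e^{-\bar y/h}\sin(\bar x/h)+O(\e_n^{1/2}B_{n-1}),
\]
provided that $\dist(\bar x,w_{n-1}\supp\alpha)\le h$. If $\lambda=0$, this holds for all $\bar x$.
\end{lemma}

\begin{proof}
Recall that $h_n=\e_n^2h$ and $w_{n-1}/h_n=h/\ell_n$. By Lemma \ref{lem-cross}, \eqref{In} and Taylor's formula, we have on $\supp\phi_n$
\[
X_t-x_*=s_n+\lambda_nr_n+O(\e_n^{3/2}h),\qquad|r_n|\lesssim\e_nh .
\]
By \eqref{height} and \eqref{pP}, the height of $Z_t(z)$ is $y(1+O(\e_n^2))$, and $W_t=1+O(\e_n^2)$.

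Let $k(s)=\frac d{ds}\frac{\bar y}{\pi(s^2+\bar y^2)}$ be the derivative of the Poisson kernel, and $\bar k(s)=h(s^2+h^2)^{-3/2}$. Then $|k|+h|k'|+h^2|k''|\lesssim\bar k$, and $\bar k$ changes by a bounded factor under translations of size $O(h)$. Taking $s_n$ as a variable in place of $y$, we find
\begin{equation}\label{natural}
\int_{Q_n}A_nh_n\,\bar k(\bar x-s_n)\,dz\lesssim\frac{A_nh_n^2w_n}{w_{n-1}h}=\frac{B_{n-1}}{\e_n}.
\end{equation}
So errors of relative size $\e_n^{3/2}$ in the integrand of \eqref{un} are acceptable. Lemma \ref{lem-K}(iii) and \eqref{phin} give
\[
u_2^n=-\int y\,k(\bar x-s_n-\lambda_nr_n)\,G_n\sin\Big(\frac{s_n-(\lambda-\lambda_n)r_n}h\Big)dz+O(\e_n^{1/2}B_{n-1}).
\]
We expand to first order in $r_n$. The result is $u_2^n=I_0+I_1+O(\e_n^{1/2}B_{n-1})$, where
\begin{gather*}
I_0=-\int yG_n\,k(\bar x-s_n)\sin(s_n/h)\,dz,\qquad I_1=\int yG_nr_n\,L(s_n)\,dz,\\
L(s)=\lambda_nk'(\bar x-s)\sin(s/h)+(\lambda-\lambda_n)h^{-1}k(\bar x-s)\cos(s/h).
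\end{gather*}

In $I_0$ we integrate by parts in $x$ against the factor $\sin(x/h_n)$ of $G_n$. Since $w_n\ge h$, this gains a factor $h_n/h=\e_n^2$ over \eqref{natural}. Thus $I_0=O(\e_nB_{n-1})$, which settles the case $\lambda=0$.

In $I_1$ we take $s=s_n$ as a variable in place of $y$:
\[
I_1=-\frac{A_n\e_nh_n^2h}{w_{n-1}}\int\alpha\Big(\frac x{w_n}\Big)\sin^2\Big(\frac x{h_n}\Big)\int\tilde\alpha\Big(\frac{s-x}{w_{n-1}}\Big)L(s)\,ds\,dx .
\]
Under the assumption on $\bar x$, the factor $\tilde\alpha$ equals one for $|s-\bar x|\le cw_{n-1}$, with a fixed $c>0$. Removing it changes the inner integral by $O(w_{n-1}^{-2})$. The Poisson kernel multiplies $e^{is/h}$ by $e^{-\bar y/h}$, so
\[
\int_\R L(s)\,ds=-\lambda h^{-2}e^{-\bar y/h}\sin(\bar x/h).
\]
Finally $\int\alpha(x/w_n)\sin^2(x/h_n)\,dx=w_n+O(h_n)$. The lemma now follows from the definition of $A_n$.
\end{proof}

\subsection{The cascade}

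\begin{lemma}\label{lem-cascade}
If $n_0$ is large enough, \eqref{In} holds for all $n_0\le n\le j$.
\end{lemma}

\begin{proof}
We argue by decreasing induction on $n$. We follow the particle issued from $z\in\supp\phi_n$ during $[0,T_n^-]$. It stays in $R_n^-$, within $O(t_n)$ of the origin. By \eqref{xY}, \eqref{pP} and \eqref{apriori},
\[
\dot Y=u_2+O(n^3t_nh_n),\qquad Y(0)=y+O(h_n^2).
\]
We list the contributions to $u_2$ along the trajectory. Those with an index larger than $j$ are absent.
\begin{itemize}
\item The current and the layers $m<n$ give $O(t_nh_n)$, by \eqref{ustar} and \eqref{strain}.
\item The layer $n$, and the layer $n+1$ before $T_{n+1}^-$, give $\lap\e_n\ell_n$, by \eqref{quiet}.
\item During $[T_{n+1}^-,T_{n+1}^+]$, which lasts $O(\tau_{n+1})$, the layer $n+1$ gives $O(h_n)$.
\item The layers $m\ge n+2$ lie in $\{y\le3h_{n+2}\}$ and have amplitude $\lap\e_n$. By Lemma \ref{lem-K}(i) they give $\lap\e_nh_{n+2}^2/h_n\le\e_n^9h_n$.
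\end{itemize}
After integration in time, all these terms are $\lap\e_n^{19}h_n\le\e_n^2\ell_n$. This proves \eqref{In} for $n=j$.

For $n<j$ there remains the layer $n+1$ during $[T_{n+1}^+,T_n^-]$. Since $V=1+O(t_n)$, this interval has length $t_n-t_{n+1}+O(t_n^2)$. By Lemma \ref{lem-emit}, \eqref{disp} and the definition of $B_n$, the contribution to $Y_n(z)$ is
\[
\e_n\ell_n\big(\lambda e^{-y/h_n}\sin(x/h_n)+O(\e_{n+1}^{1/2})\big).
\]
The left-hand side of \eqref{In} is therefore at most $(C\e_{n+1}^{1/2}+e^{Cn}\e_n)\,\e_n\ell_n$, with $C$ independent of $n,n_0,j$. As $\e_{n+1}/\e_n\to0$, this is at most $\e_n^{3/2}\ell_n$ when $n_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Let $n=n_0-1$ and $t^\sharp=t_n/2\in[T_{n_0}^+,T_n^-]$. Consider
\[
\mathcal M_{j,\lambda}=\sup_{|x|\le t_n}|u_2(t^\sharp,x,h_n)| .
\]
As in the last proof, the current and the layers $m\ge n+2$ contribute $\lap\e_n^9h_n$, whereas $B_n\ge\e_n^8h_n$. The layer $n_0$ is described by Lemmas \ref{lem-emit} and \ref{lem-cascade}. The set $w_n\supp\alpha$ contains points where $\sin(\bar x/h_n)=1$, and $e^{-1}>1/3$. So we can fix $n_0$ such that
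\begin{equation}\label{gap}
\mathcal M_{j,0}\le B_n/10,\qquad\mathcal M_{j,1}\ge B_n/4\qquad\text{for all }j\ge n_0 .
\end{equation}

By Proposition \ref{prop-compact}, along a subsequence $j\to\infty$, the solutions with $\lambda=0$ and with $\lambda=1$ converge in the sense of \eqref{conv} to two global weak solutions on $(\OM,b)$. Both have initial vorticity $\om^0$. The maps $f$ and $\sigma$ converge smoothly on compact subsets of $\HH$, and the fields $u(t^\sharp)$ are equicontinuous. Hence these fields converge locally uniformly to the fields $\na^\perp(\sigma\,\psi\circ f)$ of the two limits. The bounds \eqref{gap} pass to the limit, so the two solutions differ at time $t^\sharp<1$, and at nearby times by continuity. Alternating between $\lambda=0$ and $\lambda=1$ along the subsequence gives a sequence without a limit.
\end{proof}

\appendix
\section{Estimates in the half-plane}\label{app}

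The Biot--Savart kernel of $\HH$ is $K(z,z')=\frac1{2\pi}\na_z^\perp\log\big(|z-z'|/|z-\overline{z'}|\big)$. Since $|z-\overline{z'}|\ge|z-z'|$,
\begin{equation}\label{Kbound}
|K(z,z')|\lesssim\min\Big(\frac1{|z-z'|},\frac{y'}{|z-z'|^2}\Big),\qquad|\na_{z'}^iK(z,z')|\lesssim\frac1{|z-z'|^{1+i}}\quad(i=1,2).
\end{equation}

\begin{lemma}\label{lem-K}
\begin{itemize}
\item[(i)] The integral $\int_{0<y'<h}|K(z,z')|\,dz'$ is $O(h)$ for all $z$, and $O(h^2/y)$ for $y\ge2h$.
\item[(ii)] Let $Z,Z'$ map a set $Q$ into $\HH\cap\{|z|\le1\}$ and push the Lebesgue measure forward to measures with bounded densities. If $|Z-Z'|\le r$, then $\int_Q|K(z,Z)-K(z,Z')|\lesssim\mu(r)$ for all $z$.
\item[(iii)] If $h/2\le y\le3h$ and $y'\le h/4$, then, with $s=x-x'$,
\[
K_2(z,z')=-y'\,\frac d{ds}\frac y{\pi(s^2+y^2)}+O\Big(\frac{y'^2}{(s^2+h^2)^{3/2}}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows by integrating the first bound in \eqref{Kbound}. In (ii), the set where $|z-Z|\le2r$ contributes $O(r)$, by the same bound. Elsewhere the integrand is $O(r|z-Z|^{-2})$. Part (iii) is Taylor's formula at $y'=0$.
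\end{proof}

\begin{lemma}\label{lem-Poisson}
In $\HH$ we have $y^{-1}|p_n-P_n|+|\na(p_n-P_n)|+y|\na^2(p_n-P_n)|\lesssim\delta_n/\tau_n$.
\end{lemma}

\begin{proof}
Write $\chi(s)=\int\hat\chi(k)e^{iks}dk$ and $\xi=1/h_n+k/\tau_n$. Then
\[
p_n=\delta_n\operatorname{Re}\int\hat\chi(k)\,e^{-ikt_n/\tau_n}\,e^{i\xi x}e^{-|\xi|y}\,dk .
\]
For $m+m'\in\{1,2\}$, applying $y^{m+m'-1}\pd_x^m\pd_y^{m'}$ replaces $e^{-|\xi|y}$ by
\[
y^{m+m'-1}(i\xi)^m(-|\xi|)^{m'}e^{-|\xi|y}.
\]
This symbol is Lipschitz in $\xi$, uniformly in $y$. Freezing it at $\xi=1/h_n$ thus costs $O(\delta_n/\tau_n)$. What we obtain is the corresponding derivative of $P_n$, without the terms in which $\chi_n$ is differentiated. Those terms are $O(\delta_n/\tau_n)$ as well. The bound on $p_n-P_n$ follows because this function vanishes on $\{y=0\}$.
\end{proof}

\end{document}
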